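\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\setenumerate{label=(\roman*)}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dvol}{dV}
\DeclareMathOperator{\divsymb}{div}
\newcommand{\defn}[1]{{\boldmath\bfseries#1}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\onf}{\mathsf{n}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Universality of Poincar\'e--Einstein moduli]{Universality of the moduli space of Poincar\'e--Einstein fillings}
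\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near each of its points, the moduli space of Poincar\'e--Einstein metrics with a given conformal boundary is the critical set of a function of finitely many variables whose critical values are the renormalized volumes.
We prove that, in each dimension $n\geq4$, every critical point of finite multiplicity arises in this way, together with each of its deformations.
The conformal boundaries can be taken locally conformally flat with positive Yamabe constant.
In particular, the renormalized volumes of finitely many fillings of one conformal class can be prescribed up to an affine change, and an isolated filling can have any nullity.
Our main tool is a formula for the change in the Einstein--Hilbert action when a thin handle is attached at infinity.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A Poincar\'e--Einstein manifold is a compact manifold with boundary $M^n$ together with a metric $g_+$ on its interior such that $\Ric_{g_+}=-(n-1)g_+$ and $z^2g_+$ extends to a $C^2$ metric on $M$, where $z$ is a defining function.
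We call $g_+$ a \defn{filling} of the induced conformal class $\kc$ on $\partial M$, which we assume is smooth.
Two fillings are \defn{equivalent} if they are isometric by a map that extends continuously to the identity on $\partial M$, and the set of equivalence classes is the \defn{moduli space} of $(M,\kc)$.
In the AdS/CFT correspondence its points are the competing saddle points, and they are weighted by their renormalized volumes $\mV$~\cite{Graham2000}.
The problem of describing this space motivates the work of Case, Khaitan, Lin, Tyrrell, and Yuan~\cite{CKLTY} on $\mV$ and other renormalized curvature integrals.

Much of the literature concerns existence, uniqueness, and compactness, and there has been rapid recent progress in dimension four (e.g.\ \cite{ChangGe,Loren,MWYZ}).
It is also known that one conformal class can be filled by infinitely many manifolds~\cite{Craig}.
Here we consider the local structure of the moduli space.
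The \defn{nullity} of a filling is the dimension of the $L^2$-kernel of the linearized Einstein operator
\begin{equation*}
 P := \nabla^\ast\nabla - 2\mathring{R}
\end{equation*}
on symmetric two-tensors.
A filling of nullity zero is isolated and persists when $\kc$ is perturbed~\cite{GrahamLee,Biquard2000,Lee}.
Anderson showed~\cite{Anderson2008,Anderson2010} that if $\pi_1(M,\partial M)=0$, then the fillings of all conformal classes together form a Banach manifold, on which the \defn{boundary map} $g_+\mapsto\kc$ is Fredholm of index zero.

The Einstein equation is variational.
Hence, near a filling of nullity $k$, Lyapunov--Schmidt reduction identifies the moduli space with the critical set of a function of $k$ variables, and the critical values compute $\mV$.
The classical example is due to Hawking and Page~\cite{HawkingPage}:
two AdS--Schwarzschild metrics merge and disappear as the boundary varies, like the critical points of $x^3-ux$.
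To understand the moduli space locally is to know which functions occur.

Our main result is that, outside a set of infinite codimension, they all do.
A critical point of a function $f$ has \defn{finite multiplicity} if the partial derivatives of $f$ generate an ideal of finite codimension in the ring of smooth germs.

\begin{theorem}
 \label{thm:main}
 Let $n\geq4$.
 Let $F(x,u)$ be a smooth function near the origin of $\bR^k\times\bR^{k'}$ such that $F(\cdot,0)$ has a critical point of finite multiplicity at $0$.
 There are a compact connected $n$-manifold $M$, a constant $c>0$, and a smooth family of conformally compact metrics $g_{x,u}$ on $M$, defined for $(x,u)$ near the origin, with the following properties.
 The conformal boundary $\kc_u$ of $g_{x,u}$ is independent of $x$, is locally conformally flat, and has positive Yamabe constant.
 Moreover:
 \begin{enumerate}
  \item If $x$ is a critical point of $F(\cdot,u)$, then $g_{x,u}$ is a filling of $\kc_u$.
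  Distinct critical points give inequivalent fillings.
  Every filling of $\kc_u$ in a neighborhood of $g_{0,u}$, of size independent of $u$, is equivalent to one of these.
  \item The nullity of such a filling is the nullity of the Hessian of $F(\cdot,u)$ at $x$.
  \item For these fillings, $\mV(g_{x,u})-cF(x,u)$ depends only on $u$.
 \end{enumerate}
\end{theorem}

Neighborhoods are taken in a Sobolev space $H^s$; see Section~\ref{sec:bg}.
When $n$ is odd, $\mV$ is computed with respect to any fixed representative of $\kc_u$.
The manifold $M$ is a boundary connected sum of copies of $D^2\times S^{n-2}$ and $S^1\times D^{n-1}$.
The proof shows that $cF$ is, up to normalization, a finite-dimensional reduction of the Einstein--Hilbert action.

Thus, at points of finite multiplicity, the variational structure is the \emph{only} restriction on the moduli space and on the way it varies with the boundary.
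For instance, taking $F(x,u)=f(x)-u\cdot x$ shows that every gradient map $\nabla f$ of finite multiplicity is a local model for the boundary map over some finite-dimensional family of conformal classes.
Theorem~\ref{thm:main} is a counterpart of the universality theorems of Mn\"ev~\cite{Mnev} and Vakil~\cite{Vakil} in algebraic geometry, and of the realization theorems of Dancer and Pol\'a\v{c}ik~\cite{DancerPolacik} for semilinear equations.
We know of no earlier result of this kind for Poincar\'e--Einstein metrics.

One consequence is that the renormalized volume cannot be used to organize the moduli space:

\begin{corollary}
 \label{cor:volumes}
 Let $n\geq4$ and $v_1,\dotsc,v_N\in\bR$.
 There are a compact $n$-manifold $M$, constants $v_0\in\bR$ and $c>0$, and a conformal class on $\partial M$ with positive Yamabe constant that has inequivalent fillings $g_1,\dotsc,g_N$ on $M$ with $\mV(g_i)=v_0+cv_i$.
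 When $n=4$ and the $v_i$ are equal, each even admissible renormalized curvature integral, in the sense of~\cite{CKLTY}, takes the same value on all of these fillings.
\end{corollary}

Another is that no test of bounded order decides whether a filling can be deformed:

\begin{corollary}
 \label{cor:rigid}
 Let $n\geq4$, $k\geq1$, and $j\geq2$.
 There is a Poincar\'e--Einstein $n$-manifold of nullity $k$ that is isolated in its moduli space, although each of its infinitesimal deformations is tangent to a curve of metrics $g_t$ with the same conformal boundary and $\Ric_{g_t}+(n-1)g_t=O(t^j)$ in $L^2$.
\end{corollary}

Theorem~\ref{thm:main} has two limitations.
The topology of $M$ depends on $F$, so it says nothing about the ball.
Also, we do not realize critical points of infinite multiplicity;
in particular, we do not decide whether a conformal class can have a continuous family of pairwise nonisometric fillings.

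The proof rests on three observations.
First, the reduced action of a disjoint union of $N$ black holes at the Hawking--Page fold has a cubic term that restricts to $x_1^3+\dotsm+x_N^3$ on a subspace.
Second, joining two boundary points $p,p'$ by a thin handle of size $\eps$ changes the reduced action by
\begin{equation*}
 -c_n\eps^{n-1}\lp T(p),T(p')\rp + o(\eps^{n-1}), \qquad c_n>0,
\end{equation*}
where $T$ is the Neumann data, regarded as a function on the kernel;
see Proposition~\ref{prop:gluing}.
The handle is that of Mazzeo and Pacard~\cite{MazzeoPacard}, who used variations of the boundary to remove the obstructions coming from the kernel.
We instead compute the obstructions and prescribe them.
The formula resembles the sewing formulas of conformal field theory.
Together with unique continuation, it shows that finitely many handles control all linear and quadratic terms of the reduced action, even though we never compute the full kernel.
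Third, every polynomial is obtained from a sum of cubes by adding linear and quadratic terms and eliminating variables.

The sections are arranged as follows:

In Section~\ref{sec:bg} we set up the gauge-fixed action and the boundary asymptotics.

In Section~\ref{sec:fold} we compute the reduced action of a union of black holes.

In Section~\ref{sec:handles} we compute the effect of attaching handles.

In Section~\ref{sec:proof} we prove Theorem~\ref{thm:main}.

In Section~\ref{sec:applications} we deduce Corollaries~\ref{cor:volumes} and~\ref{cor:rigid}.

\section{Conventions and background}
\label{sec:bg}

Throughout, $n\geq4$ and $m:=n-1$.
Given a metric $g$ and a symmetric two-tensor $h$, set $(\mathring{R}h)_{ab}:=R_{acbd}h^{cd}$, so that $\mathring{R}g=\Ric$.
Set $\delta:=-\divsymb$ and
\begin{equation*}
 \widehat{h}:=h-\tfrac12(\tr h)g, \qquad Bh:=\delta\widehat{h}, \qquad G(g):=\Ric-\tfrac12Rg-\tfrac12m(m-1)g .
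\end{equation*}
Thus $G(g)=0$ if and only if $\Ric=-mg$.
We use three standard facts~\cite[Chapters~1 and~12]{Besse}.
First, $B\mL_Xg=(\nabla^\ast\nabla-\Ric)X$ for every vector field $X$.
Second, if $G(g)=0$, then $DG(h)+B^\ast Bh=\frac12\widehat{Ph}$.
Third, on a hyperbolic manifold $P$ commutes with $h\mapsto\widehat h$, and Koiso's Bochner formula gives
\begin{equation}
 \label{eqn:koiso}
 \int\lp Ph,h\rp\dvol\geq(n-2)\int|h|^2\dvol
\end{equation}
for compactly supported $h$.

A \defn{reference metric} is a smooth conformally compact metric $g$ that is hyperbolic outside a compact set and satisfies $\Ric\leq-(n-2)g$.
Each boundary point is then the center of a \defn{M\"obius chart};
i.e.\ an isometry onto a half-ball about the origin of the upper half-space, with metric $z^{-2}(dz^2+|dy|^2)$.
In such a chart we set $\sigma:=(z^2+|y|^2)^{1/2}$, and we take components of tensors in the orthonormal frame $e_0:=z\partial_z$, $e_i:=z\partial_{y^i}$.

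Fix an integer $s>n/2+4$, and let $H^s$ be the unweighted Sobolev space of $g$.
A tensor that is $O(z^m)$ with its covariant derivatives lies in $H^s$.
By boundary regularity~\cite{CDLS}, every filling of the conformal boundary of $g$ is equivalent to one in $g+H^s$.

For small $h\in H^s$, define $\Phi(h)\in H^{s-2}$ by
\begin{equation*}
 \int\lp\Phi(h),\kappa\rp_g\dvol_g=\int\lp G(g+h),\kappa\rp_{g+h}\dvol_{g+h}+\int\lp Bh,B\kappa\rp_g\dvol_g
\end{equation*}
for all $\kappa$, where $B$ is defined by $g$.
The \defn{action} is
\begin{equation*}
 \mA(h):=\int\ka(h)\dvol_g, \qquad \ka(h):=\int_0^1\lp\Phi(th),h\rp\,dt .
\end{equation*}
This is the Einstein--Hilbert action of $g+h$ relative to $g$, plus the gauge-fixing term $\frac12\|Bh\|_{L^2}^2$.
Its gradient is $\Phi$.
The operator $L_h:=D\Phi(h)$ is elliptic and self-adjoint with domain $H^2$, being a symmetric perturbation, with small relative bound, of $\kappa\mapsto\frac12\nabla^\ast\nabla\widehat\kappa$.
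Where $g$ is hyperbolic,
\begin{equation}
 \label{eqn:hyperbolic}
 \Phi(h)=\tfrac12\widehat{Ph}+O(|h|_2^2), \qquad \ka(h)=\tfrac14\lp\widehat{Ph},h\rp+O(|h|_2^3),
\end{equation}
with $|h|_2:=|h|+|\nabla h|+|\nabla^2h|$.

The derivatives of $\Phi$ and $\mA$ are bounded in terms of $\|G(g)\|_{H^{s-2}}$ and bounds on the geometry of $g$, by which we mean bounds on the injectivity radius and on the curvature and its derivatives.
Below, ``small'' means small in $H^s$ in terms of the bounds on the geometry only.

An \defn{infinitesimal deformation} of a filling $g_+$ is a solution $\kappa\in H^s$ of $DG(\kappa)=0$.
It is \defn{trivial} if $\kappa=\mL_Xg_+$ with $X\in H^{s+1}$.
The next lemma is a version of the usual slice theorem (cf.\ \cite{Biquard2000}).

\begin{lemma}
 \label{lem:gauge}
 Let $h$ be small.
 \begin{enumerate}
  \item $\Phi(h)=0$ if and only if $G(g+h)=0$ and $Bh=0$.
  \item There is a diffeomorphism $\exp X$, with $X\in H^{s+1}$, that carries $g+h$ to a metric $g+h'$ with $Bh'=0$.
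  The tensor $h'$ depends continuously on $h$, satisfies $\|h'\|_{H^s}\leq C\|h\|_{H^s}$, and equals $h$ if $Bh=0$.
  \item If $\Phi(h)=0$, then $\ker L_h$ is a complement to the trivial deformations in the space of infinitesimal deformations of $g+h$.
  Its dimension is the nullity of $g+h$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 The operator $D_hX:=B\mL_X(g+h)$ is a small perturbation of $\nabla^\ast\nabla-\Ric$.
 Hence it is invertible and $\int\lp D_hX,X\rp\geq\frac12\|X\|_{H^1}^2$.
 The contracted Bianchi identity gives
 \begin{equation}
  \label{eqn:bianchi}
  \int\lp\Phi(h),\mL_X(g+h)\rp\dvol_g=\int\lp Bh,D_hX\rp\dvol_g .
 \end{equation}
 Taking $X=Bh$ proves (i).

 For (ii), apply the Implicit Function Theorem to the equation $B_{(\exp X)^\ast g}(g+h)=0$, whose linearization in $X$ at the origin is $-D_0$.

 For (iii), note that $h$ lies in every $H^{s'}$ by elliptic regularity.
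 Linearizing Equation~\eqref{eqn:bianchi} shows that $L_h\kappa=0$ if and only if $DG(\kappa)=0$ and $B\kappa=0$.
 Since $D_h$ is invertible, these tensors form a complement to the trivial deformations.
 The same argument, with the gauge defined by $g+h$, shows that $\ker P$ is another complement.
\end{proof}

We next describe solutions near infinity.

\begin{lemma}
 \label{lem:asymptotics}
 Let $h_\xi$ be a smooth family of small tensors with $\Phi(h_\xi)=0$ in a M\"obius chart.
 On any smaller half-ball,
 \begin{equation}
  \label{eqn:asymptotics}
  h_\xi=z^mT_\xi(y)+O(z^{m+1/2}),
 \end{equation}
 where $T_\xi(y)$ is smooth in $(\xi,y)$, tangential, and trace-free.
 The estimate is preserved by $z\partial_z$, $\partial_y$, and $\partial_\xi$.
 The constants depend only on the half-balls and on bounds for the $\xi$-derivatives of $h_\xi$ in $H^s$.
\end{lemma}

\begin{proof}
 On $\bH^n$, the operator $P$ is an isomorphism $H^2\to L^2$, and an isomorphism of weighted H\"older spaces $C^{2,\alpha}_\nu\to C^{0,\alpha}_\nu$ for $0<\nu<m$.
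 These are inverted by the same Green operator~\cite[Theorem~C, Proposition~D, and Chapter~5]{Lee}.
 By a Neumann series, the same holds for $P-E$ and the weights $\nu=\frac34,\frac74,\dotsc,m-\frac14$ whenever $E$ is a second-order operator whose coefficients are small in $C^{0,\alpha}$.

 Set $\nu_0:=m-\frac14$.
 Suppose that $(P-E)v\in C^{0,\alpha}_{\nu_0}$ on a half-ball, and that $v\in H^s$ or $v\in C^{2,\alpha}_{\nu_0-1}$.
 The commutator of $P-E$ with a cutoff function that is smooth up to the boundary has coefficients of size $O(z)$.
 Multiplying by finitely many cutoff functions, and gaining up to one power of $z$ each time, we obtain $v\in C^{2,\alpha}_{\nu_0}$ on any smaller half-ball.

 By Equation~\eqref{eqn:hyperbolic}, this applies to $v=h_\xi$.
 The equation $\Phi=0$ is invariant under translations in $y$, so each $\partial_y^\beta\partial_\xi^\gamma h_\xi$ solves the linearized equation with a right-hand side that is at least quadratic in lower derivatives.
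 By induction and Schauder estimates, all of these tensors and their covariant derivatives are $O(z^{\nu_0})$.

 Write $P=I(z\partial_z)+(\text{terms containing }z\partial_y)$.
 Then $I(z\partial_z)h_\xi=O(z^{m+3/4})$.
 The indicial roots of $P$ are $0$ and $m$ on tangential trace-free tensors, and $-1$, $m+1$, and $\frac12(m\pm\sqrt{m^2+8m})$ on the remaining components~\cite{Lee,MazzeoPacard}.
 Only $m$ lies in $[\nu_0,m+\frac34]$.
 Integrating this ordinary differential equation and its derivatives in $(\xi,y)$ gives the result.
\end{proof}

We call $T$ the \defn{Neumann data}.
Rotating the chart conjugates $T$, and dilating the chart multiplies $T$ by a positive constant.
Lemma~\ref{lem:asymptotics} shows that $g+h$ is a filling if $\Phi(h)=0$, and that its Weyl tensor satisfies
\begin{equation*}
 W_{0i0j}=-\tfrac12m(m-2)z^mT_{ij}+o(z^m).
\end{equation*}
An equivalence of fillings is $C^1$-asymptotic to the identity at infinity, because its blow-ups are isometries of $\bH^n$ that fix the boundary.
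Hence equivalent fillings have the same Neumann data.
Likewise, linearizing this formula defines the Neumann data $T[\kappa]$ of an infinitesimal deformation, and $T[\kappa]=0$ if $\kappa$ is trivial.
We need the converse, which is the unique continuation theorem behind Anderson's result on the boundary map.

\begin{theorem}[\cite{Anderson2010,AndersonHerzlich,Biquard2008}]
 \label{thm:uc}
 Let $(M,g_+)$ be a connected Poincar\'e--Einstein manifold with $\pi_1(M,\partial M)=0$.
 An infinitesimal deformation whose Neumann data vanishes is trivial.
\end{theorem}

Finally, the critical values of the action are renormalized volumes.

\begin{lemma}
 \label{lem:volume}
 If $h$ is small and $\Phi(h)=0$, then $\mA(h)-2m\mV(g+h)$ depends only on $g$.
\end{lemma}

\begin{proof}
 Let $\varrho$ be a geodesic defining function for $g$, and set
 \begin{equation*}
  I_\eps(g'):=\int_{\varrho>\eps}\bigl(R_{g'}+m(m-1)\bigr)\dvol_{g'} .
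 \end{equation*}
 The derivative of $I_\eps(g+th)$ in $t$ is $-\int\lp G(g+th),h\rp$ plus the flux of $\divsymb h-d\tr h$ through $\{\varrho=\eps\}$.
 The flux is $O(\eps^{1/2})$ by Equation~\eqref{eqn:asymptotics}, since $T$ is tangential and trace-free.
 As $Bh=0$, we obtain $\mA(h)=\lim_{\eps\to0}\bigl(I_\eps(g)-I_\eps(g+h)\bigr)$.
 The integrand of $I_\eps(g+h)$ is $-2m$.
 Moreover, by Equation~\eqref{eqn:asymptotics}, the corresponding geodesic defining function for $g+h$ is $\varrho\bigl(1+O(\varrho^{m+1/2})\bigr)$, so using it instead changes the volume by $o(1)$.
 Taking finite parts completes the proof.
\end{proof}

\section{Black holes at the fold}
\label{sec:fold}

Consider metrics of the form
\begin{equation}
 \label{eqn:ansatz}
 V(r)^{-1}dr^2+U(r)^2V(r)\,d\tau^2+r^2g_{S^{n-2}} .
\end{equation}
Direct computation gives
\begin{equation}
 \label{eqn:ansatz-G}
 G_\tau^\tau=\frac{n-2}{2r^{n-2}}\bigl(r^{n-3}(V-1-r^2)\bigr)', \qquad G_r^r=G_\tau^\tau+\frac{(n-2)VU'}{rU} .
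\end{equation}
For $a>0$, set
\begin{equation*}
 \mu(a):=a^{n-3}(1+a^2), \quad V_a:=1+r^2-\mu(a)r^{3-n}, \quad \beta(a):=\frac{4\pi}{V_a'(a)}=\frac{4\pi a}{(n-1)a^2+n-3} .
\end{equation*}
The \defn{black hole} of radius $a$ is the metric~\eqref{eqn:ansatz} with $V=V_a$, $U=1$, $r\geq a$, and $\tau\in\bR/\beta(a)\mathbb{Z}$.
It is a Poincar\'e--Einstein metric on $D^2\times S^{n-2}$ that fills a round $S^1\times S^{n-2}$.
Its Neumann data is $\mu(a)$ times a fixed nonzero tensor.
The function $\beta$ has exactly one critical point, namely $a_\ast:=\sqrt{(n-3)/(n-1)}$, and $\beta''(a_\ast)<0$.

Fix $N\geq1$.
Let $(M_0,g_0)$ be the disjoint union of $N$ black holes of radius $a_\ast$ and one black hole of radius $1$.
Replacing $\mu$ by $0$ gives a hyperbolic metric.
Hence cutting off $\mu$ at a large value of $r$ produces a reference metric $g$, with uniformly bounded geometry, such that $g_0-g$ is arbitrarily small in $H^s$.
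Fix such a $g$.
By Lemma~\ref{lem:gauge}, we may identify $g_0$ with $g+h_0$, where $h_0$ is small and $\Phi(h_0)=0$.

The operator $L_{h_0}$ is Fredholm by Equations~\eqref{eqn:koiso} and~\eqref{eqn:hyperbolic}, since $h_0$ decays at infinity.
Let $\phi_1,\dotsc,\phi_K$ be a basis for its kernel, and choose smooth compactly supported tensors $\psi_i$ with $\int\lp\phi_i,\psi_j\rp=\delta_{ij}$.
Given $\xi\in\bR^K$, consider the system
\begin{equation}
 \label{eqn:system}
 \Phi(h)=\sum_i\lambda_i\psi_i, \qquad \int\lp h-h_0,\psi_i\rp\dvol_g=\xi_i
\end{equation}
for $(h,\lambda)$.
Up to a sign, its linearization at $h$ is the self-adjoint operator
\begin{equation*}
 \mathbb{L}_h(\kappa,\lambda):=\Bigl(L_h\kappa-\sum_i\lambda_i\psi_i,\ -\int\lp\kappa,\psi_j\rp\dvol_g\Bigr).
\end{equation*}
The operator $\mathbb{L}_{h_0}$ is Fredholm and injective, and hence invertible.
Thus the system~\eqref{eqn:system} has a smooth family of solutions $(h_\xi,\lambda(\xi))$ for small $\xi$, with $\partial_{\xi_i}h_\xi=\phi_i$ at $\xi=0$.

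The \defn{reduced action} $A_0(\xi):=\mA(h_\xi)$ has gradient $\lambda(\xi)$.
For any curve through $h_0$ that is tangent to $\phi\in\ker L_{h_0}$, the first two derivatives of $\mA$ vanish at $h_0$ and the third is $D^3\mA(\phi,\phi,\phi)$.
Therefore
\begin{equation}
 \label{eqn:A0}
 A_0(\xi)=A_0(0)+C(\xi)+O(|\xi|^4),
\end{equation}
where $C(\xi):=\frac16D^3\mA(\phi,\phi,\phi)$ and $\phi=\sum\xi_i\phi_i$.
The following computation is essentially that of the off-shell black hole action (cf.\ \cite{York}).

\begin{lemma}
 \label{lem:fermat}
 There is an $N$-dimensional subspace of $\bR^K$ on which, in suitable linear coordinates, $C$ equals $x_1^3+\dotsm+x_N^3$.
\end{lemma}

\begin{proof}
 The action is a sum over the components of $M_0$.
 It therefore suffices to find, on a black hole of radius $a_\ast$, an element of the kernel on which $C$ is nonzero.

 Let $\chi(r)$ equal $1$ near $r=a_\ast$ and vanish for large $r$.
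 For $a$ near $a_\ast$, let $g_a$ be the metric~\eqref{eqn:ansatz} with $\tau\in\bR/\beta(a_\ast)\mathbb{Z}$ and
 \begin{equation*}
  V=V_a, \qquad U=1+\bigl(\beta(a)/\beta(a_\ast)-1\bigr)\chi .
 \end{equation*}
 Near $r=a$ this is the black hole of radius $a$, so $g_a$ is smooth.
 After a radial diffeomorphism, $a\mapsto g_a$ is a smooth curve in $g+H^s$.
 Since $U=1+O((a-a_\ast)^2)$, its tangent at $a_\ast$ is an infinitesimal deformation.
 Pulling back by the flow of a vector field, we arrange that this tangent lies in $\ker L_{h_0}$.
 The gauge-fixing term is then $O((a-a_\ast)^4)$.

 The rest of the action has derivative $\int\lp G(g_a),\partial_ag_a\rp\dvol_{g_a}$, which is unaffected by the diffeomorphisms.
 We compute it in the coordinate $r$.
 By Equation~\eqref{eqn:ansatz-G}, $G_\tau^\tau=0$, so only the $rr$-component contributes.
 The result is
 \begin{equation*}
  (n-2)|S^{n-2}|\beta(a_\ast)\mu'(a)\int U'\,dr=(n-2)|S^{n-2}|\mu'(a)\bigl(\beta(a_\ast)-\beta(a)\bigr).
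 \end{equation*}
 Its second derivative at $a_\ast$ is nonzero, because $\mu'>0$ and $\beta''(a_\ast)<0$.
\end{proof}

Since $\Phi(h_\xi)=0$ near infinity, Lemma~\ref{lem:asymptotics} defines the Neumann data $T_\xi$ for all small $\xi$.
The black hole of radius $1$ is included for the sake of the next lemma.

\begin{lemma}
 \label{lem:independent}
 The tensors $T_0,T[\phi_1],\dotsc,T[\phi_K]$ on $\partial M_0$ are linearly independent.
\end{lemma}

\begin{proof}
 By Theorem~\ref{thm:uc} and Lemma~\ref{lem:gauge}, the tensors $T[\phi_i]$ are independent.
 It remains to show that the black hole of radius $1$ has no infinitesimal deformation $\kappa$ with $T[\kappa]=T_0$.

 Suppose that it does.
 We may assume that $\kappa\in\ker P$ and, by averaging, that $\kappa$ is invariant under $O(2)\times O(n-1)$.
 For small $t$, using the radius of the spheres as the coordinate $r$ puts $g_0+t\kappa$ in the form~\eqref{eqn:ansatz}, with $U\to1$ at infinity.
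 Equation~\eqref{eqn:ansatz-G} implies that, to first order in $t$, we have $U=1$ and $V=V_{a(t)}$ for some function $a(t)$.
 Since $T[\kappa]\neq0$, we have $a'(0)\neq0$.
 On the other hand, $g_0+t\kappa$ is smooth, so $UV'=4\pi/\beta(1)$ at the zero of $V$.
 Hence $\beta'(1)a'(0)=0$, which is impossible because $a_\ast\neq1$.
\end{proof}

\section{The effect of a handle on the action}
\label{sec:handles}

Orient $M_0$.
A \defn{handle} is a pair of oppositely oriented M\"obius charts $(z,y)$ and $(z',y')$, centered at points $p,p'\in\partial M_0$.
Its \defn{coupling} is the smooth function
\begin{equation*}
 w(\xi):=\lp T_\xi(p),T_\xi(p')\rp ,
\end{equation*}
where the two matrices are computed in these charts.
The handle is attached by means of the inversion
\begin{equation}
 \label{eqn:inversion}
 (z',y')=\eps\,\sigma^{-2}(z,y),
\end{equation}
which is a hyperbolic isometry with $\sigma\sigma'=\eps$.

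We begin with a computation on $\bH^n$.
The constant that appears is, up to normalization, that of the graviton propagator (cf.\ \cite{LiuTseytlin}).

\begin{lemma}
 \label{lem:flux}
 Let $T,T'$ be constant trace-free symmetric $m\times m$ matrices.
 Set $v:=z^mT$ and $v':=(z')^mT'$, using the frames of two charts related by Equation~\eqref{eqn:inversion}.
 Let $\chi(\sigma)$ vanish for small $\sigma$ and equal $1$ for large $\sigma$.
 Then
 \begin{equation*}
  \int_{\bH^n}\lp P(\chi v),v'\rp\dvol=-2c_n\eps^m\lp T,T'\rp ,
 \end{equation*}
 where $c_n>0$ depends only on $n$.
\end{lemma}

\begin{proof}
 We have $Pv=Pv'=0$.
 By Green's formula, the integral is the negative of the flux
 \begin{equation*}
  \oint\bigl(\lp\nabla_\onf v,v'\rp-\lp v,\nabla_\onf v'\rp\bigr)
 \end{equation*}
 through any hemisphere $\{\sigma=\mathrm{const}\}$, where $\onf$ points toward increasing $\sigma$.
 There is no contribution from infinity, since $|v||v'|=O(z^{2m})$.
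 By scaling we may assume that $\eps=1$ and use $\{\sigma=1\}$.
 The flux is an $O(m)$-invariant bilinear form in $(T,T')$, and hence a multiple of $\lp T,T'\rp$.

 Take $T'=T$.
 Then $v'$ is the reflection of $v$ across the hemisphere.
 Thus the flux is $2\oint\lp\nabla_\onf v,\mathsf{R}v\mathsf{R}\rp$, where $\onf=ze_0+\sum y^ie_i$ and $\mathsf{R}:=1-2\onf\otimes\onf$.
 Since $\nabla_{e_0}e_j=0$ and $\nabla_{e_i}e_j=\delta_{ij}e_0$,
 \begin{equation*}
  \nabla_\onf v=z^m\bigl(mzT+e_0\otimes Ty+Ty\otimes e_0\bigr).
 \end{equation*}
 Therefore
 \begin{equation*}
  \lp\nabla_\onf v,\mathsf{R}v\mathsf{R}\rp=z^{2m+1}\bigl(m|T|^2-4(m+1)|Ty|^2+4(m+2)\lp Ty,y\rp^2\bigr).
 \end{equation*}
 The average of the last factor over the sphere $|y|^2=t$ is
 \begin{equation*}
  \frac{|T|^2}{m}\bigl(m^2-4(m+1)t+8t^2\bigr).
 \end{equation*}
 This is positive for all $t$ when $T\neq0$, because $(m+1)^2<2m^2$ for $m\geq3$.
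\end{proof}

Now fix finitely many handles, indexed by $\alpha$, with distinct centers and with couplings $w_\alpha$.
By Lemma~\ref{lem:independent}, there is a finite set $Z\subset\partial M_0$, containing none of the centers, on which the tensors $T[\phi_i]$ are independent.
After dilating the charts, we may assume that the half-balls $\{\sigma\leq2\}$ are disjoint from one another, from $Z$, and from the supports of the $\psi_i$.

Fix a vector $\ell^0=(\ell^0_\alpha)$.
For $\ell$ near $\ell^0$ and small $\eps>0$, set $\eps_\alpha:=\eps e^{-\ell_\alpha}$.
For each $\alpha$, remove $\{\sigma\leq\eps_\alpha\}$ and $\{\sigma'\leq\eps_\alpha\}$, and identify the \defn{neck} $\{\eps_\alpha<\sigma<1\}$ with $\{\eps_\alpha<\sigma'<1\}$ by Equation~\eqref{eqn:inversion}, with $\eps_\alpha$ in place of $\eps$.
The result is a manifold $M_\eps$ with a reference metric $g_\ell$ whose geometry satisfies the same bounds as that of $g$.

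On a neck, $g_\ell=(\sigma/z)^2(dt^2+g_{S^m_+})$ with $t:=-\log\sigma$.
Changing $\ell_\alpha$ amounts to replacing $dt$ by $\bigl(1+(\ell_\alpha-\ell_\alpha^0)b(t)\bigr)dt$, where $b$ is a fixed bump function with integral one.
In this way $g_\ell$ is a smooth family on a manifold that is independent of $\ell$, and its $\ell$-derivatives are bounded uniformly in $\eps$.

\begin{proposition}
 \label{prop:gluing}
 There are balls about $0\in\bR^K$ and about $\ell^0$, independent of $\eps$, on which the following hold for all small $\eps$.
 The system~\eqref{eqn:system} on $(M_\eps,g_\ell)$ has a smooth family of small solutions $h_{\xi,\ell}$, which are locally unique.
 Set $A_\eps(\xi,\ell):=\mA(h_{\xi,\ell})$.
 \begin{enumerate}
  \item $\Phi(h_{\xi,\ell})=0$ if and only if $\xi$ is a critical point of $A_\eps(\cdot,\ell)$.
  In this case the nullity of $g_\ell+h_{\xi,\ell}$ is that of the Hessian of $A_\eps(\cdot,\ell)$.
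  \item Distinct critical points of $A_\eps(\cdot,\ell)$ give inequivalent fillings.
  \item The conformal boundary of $g_\ell$ has positive Yamabe constant.
  \item As $\eps\to0$,
  \begin{equation*}
   \eps^{-m}\bigl(A_\eps(\xi,\ell)-A_0(\xi)\bigr)\longrightarrow-c_n\sum_\alpha e^{-m\ell_\alpha}w_\alpha(\xi)
  \end{equation*}
  uniformly, together with all derivatives in $(\xi,\ell)$.
 \end{enumerate}
\end{proposition}

\begin{proof}
 \emph{The approximate solution.}
 Let $\chi$ be the function on $M_0$ that, in each chart, is a fixed cutoff function of $\log(\sigma/\eps^{3/5})$ vanishing for $\sigma\leq\eps^{3/5}$ and equal to $1$ for $\sigma\geq2\eps^{3/5}$.
 Set $\chi=1$ outside the charts.
 On each neck, $\chi h_\xi$ determines two tensors $\kappa$ and $\kappa'$, one from each chart.
 Define $\widetilde{h}_{\xi,\ell}$ on $M_\eps$ to be $\kappa+\kappa'$ on the necks and $h_\xi$ elsewhere.

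 By Lemma~\ref{lem:asymptotics}, $h_\xi$ and its covariant derivatives are $O(z^m)$.
 Hence
 \begin{equation}
  \label{eqn:tail}
  \|(1-\chi)h_\xi\|_{H^s(M_0)}=O(\eps^{3m/5}).
 \end{equation}
 On the intersection of the supports of $\kappa$ and $\kappa'$ we have $\sigma,\sigma'=O(\eps^{2/5})$.
 Since $zz'=\eps_\alpha(z/\sigma)^2$, on this set
 \begin{equation}
  \label{eqn:overlap}
  |\kappa|_2|\kappa'|_2\leq C\eps^m(z/\sigma)^{2m}, \qquad |\kappa|_2+|\kappa'|_2\leq C\eps^{2m/5},
 \end{equation}
 and similarly for higher derivatives.
 The function $(z/\sigma)^{2m}$ has bounded integral over each slab $\{t_0<t<t_0+1\}$.
 It follows that
 \begin{equation}
  \label{eqn:error}
  \Bigl\|\Phi(\widetilde{h}_{\xi,\ell})-\sum_i\lambda_i(\xi)\psi_i\Bigr\|_{H^{s-2}}=O(\eps^{3m/5}).
 \end{equation}

 \emph{The exact solution.}
 Choose functions $\eta_0,\eta_1$ with $\eta_0^2+\eta_1^2=1$ that depend only on $t$ on each neck and whose derivatives are $O(|\log\eps|^{-1})$.
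 We require that $\eta_0$ vanish where $\sigma,\sigma'\leq\eps^{1/4}$ and that $\eta_1$ be supported where $\sigma,\sigma'\leq\eps^{1/8}$.
 Let $\mathbb{L}$ be the linearization of the system~\eqref{eqn:system} at $\widetilde{h}_{0,\ell}$.
 On the support of $\eta_0$, it agrees with the invertible operator $\mathbb{L}_{h_0}$ on $M_0$.
 On the support of $\eta_1$, the metric is hyperbolic and $\widetilde{h}_{0,\ell}\to0$, so Equations~\eqref{eqn:koiso} and~\eqref{eqn:hyperbolic} apply.
 Estimating $\eta_0v$ and $\eta_1v$ separately gives
 \begin{equation*}
  \|v\|_{H^2}+|\lambda|\leq C\|\mathbb{L}(v,\lambda)\|_{L^2\oplus\bR^K}+o(1)\|v\|_{H^2} .
 \end{equation*}
 Since $\mathbb{L}$ is self-adjoint and elliptic, it is invertible, and its inverse $H^{s-2}\oplus\bR^K\to H^s\oplus\bR^K$ is bounded uniformly in $\eps$.

 The Inverse Function Theorem therefore applies on a ball of fixed radius about $(\widetilde{h}_{0,\ell},0)$.
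 By Equation~\eqref{eqn:error}, it yields solutions $h_{\xi,\ell}$, unique in this ball, with
 \begin{equation}
  \label{eqn:correction}
  \|h_{\xi,\ell}-\widetilde{h}_{\xi,\ell}\|_{H^s}=O(\eps^{3m/5}).
 \end{equation}
 Differentiating the system shows that each derivative of $h_{\xi,\ell}$ in $(\xi,\ell)$ is bounded in $H^s$ uniformly in $\eps$.
 Hence each derivative of $A_\eps$ is bounded uniformly in $\eps$.

 \emph{Proof of} (i)--(iii).
 The $\xi$-gradient of $A_\eps$ is the multiplier $\lambda$ in the system~\eqref{eqn:system}.
 At a critical point, differentiating the system in $\xi$ identifies the kernel of the Hessian with the kernel of $L_{h_{\xi,\ell}}$.
 Lemma~\ref{lem:gauge} now gives (i).

 Near $Z$ we have $h_{\xi,\ell}\to h_\xi$ uniformly, and Lemma~\ref{lem:asymptotics} holds with constants independent of $\eps$.
 Thus the Neumann data of $h_{\xi,\ell}$ on $Z$ converges to $T_\xi|_Z$ in $C^1$ as a function of $\xi$.
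 The limit is an immersion at $\xi=0$.
 Hence the Neumann data determines $\xi$ on a fixed smaller ball, which gives (ii).

 Remove the centers from $\partial M_0$, and choose a representative of the conformal class that equals the cylindrical metric $\sigma^{-2}|dy|^2$ for $\sigma<1$ in each chart.
 It induces a representative on $\partial M_\eps$.
 On the punctured boundary, its conformal Laplacian is bounded below by a positive constant on compactly supported functions.
 This follows from conformal invariance, the positive scalar curvature of $S^1\times S^{n-2}$, and Hardy's inequality, since $m\geq3$.
 On the necks the scalar curvature is $(m-1)(m-2)>0$.
 Splitting a function by $\eta_0$ and $\eta_1$ changes the quadratic form by $o(1)$ times the squared $L^2$-norm.
 This gives (iii).

 \emph{Proof of} (iv).
 The difference in Equation~\eqref{eqn:correction} is orthogonal to each $\psi_i$.
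 By Equations~\eqref{eqn:error} and~\eqref{eqn:correction}, $A_\eps=\mA(\widetilde{h}_{\xi,\ell})+O(\eps^{6m/5})$.
 Similarly, Equation~\eqref{eqn:tail} shows that the action of $\chi h_\xi$ on $M_0$ is $A_0(\xi)+O(\eps^{6m/5})$.
 Since the action is the integral of a local density,
 \begin{equation*}
  A_\eps-A_0=\sum_\alpha\int_{\text{neck }\alpha}\bigl(\ka(\kappa+\kappa')-\ka(\kappa)-\ka(\kappa')\bigr)\dvol+O(\eps^{6m/5}).
 \end{equation*}
 By Equations~\eqref{eqn:hyperbolic} and~\eqref{eqn:overlap} and integration by parts, the integral over a neck is
 \begin{equation*}
  \frac12\int\lp\widehat{P\kappa},\kappa'\rp\dvol+O(\eps^{m+1}).
 \end{equation*}
 Write $P\kappa=[P,\chi]h_\xi+\chi Ph_\xi$.
 Since $Ph_\xi=O(|h_\xi|_2^2)$, the second term contributes $O(\eps^{m+1})$.
 The first is supported in the slab $\{\eps^{3/5}\leq\sigma\leq2\eps^{3/5}\}$.
 There, by Lemma~\ref{lem:asymptotics},
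 \begin{equation*}
  h_\xi=z^m\bigl(T_\xi(p_\alpha)+O(\eps^{3/10})\bigr), \qquad \kappa'=(z')^m\bigl(T_\xi(p_\alpha')+O(\eps^{1/5})\bigr),
 \end{equation*}
 with the same estimates for derivatives.
 Lemma~\ref{lem:flux} now yields
 \begin{equation*}
  A_\eps(\xi,\ell)-A_0(\xi)+c_n\eps^m\sum_\alpha e^{-m\ell_\alpha}w_\alpha(\xi)=O(\eps^{m+1/5}).
 \end{equation*}
 Every derivative of the left-hand side is bounded uniformly in $\eps$.
 Interpolating between the $C^0$-norm and a sufficiently high $C^j$-norm shows that any given derivative is $O(\eps^{m+1/10})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Let $J$ be the space of polynomials on $\bR^K$ of degree at most two with no constant term.
Denote by $[w]\in J$ the second-order Taylor polynomial at $0$ of $w-w(0)$.
We first show that handles control all of $J$.

\begin{lemma}
 \label{lem:span}
 The handles and $\ell^0$ can be chosen so that $M_\eps$ is connected, the polynomials $[w_\alpha]$ span $J$, and $\sum_\alpha e^{-m\ell_\alpha^0}[w_\alpha]=0$.
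\end{lemma}

\begin{proof}
 For the moment, allow the centers of the handles to coincide.
 Let $\Lambda$ be a linear functional on $J$ such that $\Lambda[w]\geq0$ for every handle.
 Rotating the second chart by $O\in SO(m)$ changes the coupling to $\lp T_\xi(p),OT_\xi(p')O^{-1}\rp$, which has average zero over $SO(m)$.
 Hence $\Lambda[w]=0$ for every handle.

 The representation of $SO(m)$ on trace-free symmetric matrices is absolutely irreducible, so by Burnside's theorem the rotations span all of its endomorphisms.
 Therefore $\Lambda[ff']=0$ whenever $f$ and $f'$ are linear combinations of components of $T_\xi$ at boundary points.
 By Lemma~\ref{lem:independent}, there are such functions $f_0=1+O(|\xi|^2)$ and $f_i=\xi_i+O(|\xi|^2)$.
 The polynomials $[f_if_j]$ and $[f_0f_i]$ span $J$.
 Thus $\Lambda=0$.

 It follows that $0$ is an interior point of the convex hull of the polynomials $[w]$, and hence of finitely many of them.
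 This property persists if we add handles, perturb the charts, or dilate them.
 We may therefore arrange that $M_\eps$ is connected and that the handles are as in Section~\ref{sec:handles}.
 Finally, an interior point of the convex hull of a finite set is a combination of all of its elements with positive coefficients.
\end{proof}

With these handles, the reduced action approximates $C$ plus any polynomial of lower degree.

\begin{proposition}
 \label{prop:cubic}
 Let $Q\subset J$ be a closed ball.
 For small $\eps$, there are numbers $\vartheta=\vartheta(\eps)>0$ tending to zero and smooth maps $\ell_\eps$ from $Q$ to a neighborhood of $\ell^0$ such that
 \begin{equation*}
  \vartheta^{-3}\Bigl(A_\eps\bigl(\vartheta\zeta,\ell_\eps(q)\bigr)-A_\eps\bigl(0,\ell_\eps(q)\bigr)\Bigr)\longrightarrow C(\zeta)+q(\zeta)
 \end{equation*}
 as $\eps\to0$, with all derivatives, on compact subsets of $\bR^K\times Q$.
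\end{proposition}

\begin{proof}
 Set $E_\eps:=\eps^{-m}(A_\eps-A_0)$.
 By Proposition~\ref{prop:gluing} and Lemma~\ref{lem:span}, the maps $\ell\mapsto[E_\eps(\cdot,\ell)]$ converge smoothly to a map that vanishes at $\ell^0$ and is a submersion there.
 Hence they have right inverses on a fixed neighborhood of $0\in J$, with derivatives bounded uniformly in $\eps$.

 Write $q=q_1+q_2$ with $q_i$ homogeneous of degree $i$.
 Fix $b>0$ small, depending on $Q$.
 Use the right inverses to define $\ell_\eps(q)$ by
 \begin{equation*}
  \bigl[E_\eps\bigl(\cdot,\ell_\eps(q)\bigr)\bigr]=b^2\eps^mq_1+bq_2 ,
 \end{equation*}
 and set $\vartheta:=b\eps^m$.
 By Taylor's theorem,
 \begin{equation*}
  \eps^m\Bigl(E_\eps\bigl(\vartheta\zeta,\ell_\eps(q)\bigr)-E_\eps\bigl(0,\ell_\eps(q)\bigr)\Bigr)=\vartheta^3q(\zeta)+O(\eps^m\vartheta^3),
 \end{equation*}
 and likewise for all derivatives in $(\zeta,q)$.
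 Now add Equation~\eqref{eqn:A0}.
\end{proof}

Suppose that $H(x,\cdot)$ has a nondegenerate critical point $y(x)$ that depends smoothly on $x$.
We say that $H(x,y(x))$ is obtained by \defn{eliminating} $y$.
Its critical points correspond to those of $H$ near the graph of $y$, with the same critical values and nullities.
By the Implicit Function Theorem, elimination is continuous under smooth perturbations of $H$ on compact sets.
Two successive eliminations amount to a single one.

We also use two results from singularity theory~\cite{AGV,Brocker}.
Let $f$ have a critical point of finite multiplicity at $0$.
\begin{itemize}
 \item \emph{Finite determinacy.} There is a $d$ such that every germ with the same $d$-jet as $f$ is obtained from $f$ by a change of coordinates, and has a Jacobian ideal containing all germs with vanishing $d$-jet.
 \item \emph{Versality.} Let $H(x,t)$ be a family with $H(\cdot,t_1)=f$. Suppose that $1$ and the functions $\partial_tH(\cdot,t_1)$ span the quotient of the ring of germs by the Jacobian ideal of $f$. Then every family $F$ with $F(\cdot,0)=f$ has the form $F(x,u)=H(X(x,u),t(u))+v(u)$ near the origin. Here $X$, $t$, and $v$ are smooth, $X(x,0)=x$, and $t(0)=t_1$.
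\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 Set $f:=F(\cdot,0)$.
 We may assume that $f(0)=0$.
 Choose $d\geq3$ as above.
 Let $t=(t_\gamma)$ denote the coefficients of the general polynomial
 \begin{equation*}
  H(x,t):=\sum_{1\leq|\gamma|\leq d}t_\gamma x^\gamma ,
 \end{equation*}
 and let $t_0$ correspond to the $d$-jet of $f$.
 We restrict $x$ and $t$ to closed unit balls about $0$ and $t_0$.

 \emph{Step 1: Lowering the degree.}
 As in the algebraic universality theorems, we introduce a variable for each monomial.
 For $|\gamma|=1$ set $y_\gamma:=x^\gamma$.
 For $2\leq|\gamma|\leq d$ introduce variables $y_\gamma,\nu_\gamma$, and write $x^\gamma=x_{i(\gamma)}x^{\gamma^-}$.
 Define
 \begin{equation*}
  H_1(x,y,\nu,t):=\sum_{1\leq|\gamma|\leq d}t_\gamma y_\gamma+\sum_{2\leq|\gamma|\leq d}\nu_\gamma\bigl(y_\gamma-x_{i(\gamma)}y_{\gamma^-}\bigr).
 \end{equation*}
 The Hessian of $H_1$ in $(y,\nu)$ is block off-diagonal with unipotent blocks, and hence is nondegenerate.
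 The unique critical point in $(y,\nu)$ has $y_\gamma=x^\gamma$.
 Thus eliminating $(y,\nu)$ gives $H$.
 Writing $\zeta_1:=(x,y,\nu)$, we have $H_1=C_1(\zeta_1)+q_t(\zeta_1)$, where $C_1$ is a cubic form independent of $t$ and $q_t$ has degree at most two and no constant term.

 \emph{Step 2: Sums of cubes.}
 By polarization, $C_1=\sum_{i=1}^Nl_i^3$ for some real linear forms $l_i$.
 After adding canceling pairs of cubes, we may assume that $(l_1,\dotsc,l_N)$ is injective.
 Use this $N$ in Section~\ref{sec:fold}.
 By Lemma~\ref{lem:fermat}, we can identify the space of $\zeta_1$ with a subspace of $\bR^K$ on which $C$ restricts to $C_1$.
 Let $\zeta_2$ denote coordinates on a complement, and set
 \begin{equation*}
  H_2(\zeta_1,\zeta_2,t):=C(\zeta_1+\zeta_2)+q_t(\zeta_1)+\Lambda|\zeta_2|^2 .
 \end{equation*}
 For $\zeta_1$ in a compact set and $\Lambda$ large, $H_2$ has a nondegenerate critical point $\zeta_2=O(\Lambda^{-1})$.
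 Eliminating $\zeta_2$ gives a function that converges smoothly to $H_1$ as $\Lambda\to\infty$.

 \emph{Step 3: Approximation.}
 Fix $\Lambda$ large, and apply Proposition~\ref{prop:cubic} to the polynomials $q=q_t+\Lambda|\zeta_2|^2$.
 For small $\eps$, write $\ell(t):=\ell_\eps(q)$ and eliminate $(y,\nu,\zeta_2)$ from
 \begin{equation*}
  \vartheta^{-3}\Bigl(A_\eps\bigl(\vartheta\zeta,\ell(t)\bigr)-A_\eps\bigl(0,\ell(t)\bigr)\Bigr).
 \end{equation*}
 The result is a smooth function $\widetilde{H}(x,t)$.
 By choosing first $\Lambda$ and then $\eps$, we make it as close to $H$ in $C^{d+1}$ as we like.
 Fix $\Lambda$ and $\eps$, and set $M:=M_\eps$.

 \emph{Step 4: Exact realization.}
 The map that sends $t$ to the $d$-jet at $0$ of $\widetilde{H}(\cdot,t)-\widetilde{H}(0,t)$ is $C^1$-close to the identity.
 It therefore takes the value $t_0$ at some $t_1$, where its derivative is invertible.
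 By finite determinacy, $\widetilde{H}(\cdot,t_1)$ equals $f$ up to a constant and a change of coordinates.
 Moreover, $1$ and the functions $\partial_t\widetilde{H}(\cdot,t_1)$ span all $d$-jets, and hence span the quotient by the Jacobian ideal.
 By versality,
 \begin{equation}
  \label{eqn:exact}
  F(x,u)=\widetilde{H}\bigl(X(x,u),t(u)\bigr)+v(u)
 \end{equation}
 near the origin, where each $X(\cdot,u)$ is a local diffeomorphism.

 Let $\zeta(x,u)\in\bR^K$ be the point whose $x$-component is $X(x,u)$ and whose other components are given by the elimination in Step~3 at $t=t(u)$.
 With $\ell:=\ell(t(u))$, define
 \begin{equation*}
  g_{x,u}:=g_\ell+h_{\vartheta\zeta(x,u),\ell} .
 \end{equation*}
 By Lemma~\ref{lem:asymptotics}, its conformal boundary $\kc_u$ is that of $g_\ell$.
 This class is locally conformally flat, and it has positive Yamabe constant by Proposition~\ref{prop:gluing}.

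 By Equation~\eqref{eqn:exact}, the critical points of $F(\cdot,u)$ near $0$ correspond to those of $A_\eps(\cdot,\ell)$ near $\vartheta\zeta(0,0)$, with the same nullities.
 Proposition~\ref{prop:gluing} now gives (ii) and the first two assertions of (i).
 Conversely, by Lemma~\ref{lem:gauge}, a filling of $\kc_u$ close to $g_{0,u}$ is equivalent to $g_\ell+h$, where $\Phi(h)=0$ and $g_\ell+h$ is again close to $g_{0,u}$.
 By local uniqueness, $h=h_{\xi,\ell}$ for a critical point $\xi$ near $\vartheta\zeta(0,0)$.
 This completes the proof of (i).
 Finally, the action of $g_{x,u}$ is $\vartheta^3F(x,u)$ plus a function of $u$.
 Lemma~\ref{lem:volume} gives (iii) with $c=\vartheta^3/(2m)$.
\end{proof}

\section{Applications}
\label{sec:applications}

Both corollaries follow from Theorem~\ref{thm:main} by a suitable choice of $F$.

\begin{proof}[Proof of Corollary~\ref{cor:volumes}]
 Apply Theorem~\ref{thm:main} to $F(x,u)=x^{2N}+\sum_{i<2N}u_ix^i$.
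 By Hermite interpolation, there is a monic polynomial $f$ of degree $2N$ with $f(i)=v_i$ and $f'(i)=0$ for $1\leq i\leq N$.
 For small $b>0$, the polynomial $b^{2N}f(x/b)$ equals $F(x,u)$ for some small $u$.
 It has critical points $bi$ with critical values $b^{2N}v_i$, and these give the required fillings.

 When $n=4$, each even admissible renormalized curvature integral is a linear combination of $\mV$ and $\int|W|^2\dvol$; see~\cite[Section~1]{CKLTY}.
 Anderson's Gauss--Bonnet formula~\cite{Anderson2001} expresses the latter in terms of $\mV$ and $\chi(M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
 Apply Theorem~\ref{thm:main} to $F(x)=\sum_{i=1}^kx_i^{j+1}$, with no parameters.
 The filling at $x=0$ is isolated and has nullity $k$.
 The tangents to the family $g_x$ at $x=0$ span the kernel of the linearization of $\Phi$.
 Along this family the derivatives of $A_\eps$ in the eliminated variables vanish, so the multiplier in the system~\eqref{eqn:system} satisfies $\lambda=O(|x|^j)$.
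 Equation~\eqref{eqn:bianchi} with $X=Bh$ then gives $\|Bh\|_{H^1}=O(|x|^j)$.
 Hence $G(g_x)=O(|x|^j)$ in $L^2$.
 Trivial deformations are accounted for by pulling back along flows.
\end{proof}

\end{document}
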